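\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathscr F}
\newcommand{\sS}{\mathscr S}
\newcommand{\sB}{\mathscr B}
\newcommand{\cM}{\mathcal M}
\newcommand{\dif}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\HK}{{\bf (H$^\alpha_K$)}}
\newcommand{\SG}{{\bf (S$^\gamma_p$)}}

\title{Stochastic heat equations with Sobolev diffusion:\\
pathwise uniqueness below the H\"older exponent $3/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

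\begin{document}
\maketitle

\begin{abstract}
We prove pathwise uniqueness and strong existence for the one-dimensional stochastic heat
equation with space-time white noise when the diffusion coefficient is bounded, is bounded
away from zero, and has a derivative in $L^r$ for some $r>3/2$. Such coefficients can have a
dense set of cusps of any order above $1/3$, whereas the earlier theorems on pathwise
uniqueness need the H\"older exponent $3/4$. Fractional Sobolev coefficients are covered as
well, and on the circle the drift may be any bounded Borel function. We also obtain a comparison
principle and stability estimates. For $\R^d$-valued equations on the circle we prove
strong well-posedness when the gradient of the diffusion coefficient is in $L^p$ with
$p>d$, $p\geq2$.
\end{abstract}

\section{Introduction and Main Results}

Let $D$ be the line $\R$ or the circle $\T=\R/\mathbb Z$, and let $T>0$. Consider the stochastic
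heat equation
\begin{equation}\label{SHE}
\partial_tu=\tfrac12\Delta u+b(t,x,u)+\sigma(t,x,u)\dot W,\quad (t,x)\in[0,T]\times D,
\quad u(0,\cdot)=\phi,
\end{equation}
where $\dot W$ is a space-time white noise. For Lipschitz coefficients the theory is classical
\cite{Wa}. For scalar equations on the line, Mytnik and Perkins \cite{MP} proved pathwise
uniqueness when $\sigma$ is H\"older continuous in $u$ of order greater than $3/4$, and Li, Xiong
and Yang \cite{LXY} have recently reached the order $3/4$ itself. For $\sigma(u)=|u|^\gamma$ with
$\gamma<3/4$, even uniqueness in law fails \cite{BMP,MMP}. These counterexamples rely on the zero of
$\sigma$. For coefficients bounded away from zero, Han proved uniqueness in law for H\"older exponents
above $3/4$ \cite{Ha1}, then above $2/3$ \cite{Ha2}, and finally for all positive exponents
\cite{Ha3}. Uniqueness in law does not, however, make the solution a function of the noise. Strong
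solutions with irregular drift were constructed in \cite{GP,BGP,Gy} for diffusion coefficients that
are at least Lipschitz, and in \cite{MN} for H\"older exponents above $3/4$.

For stochastic differential equations, nondegeneracy allows the regularity of $\sigma$ to be measured
in an integral sense. In dimension one this is the content of the theorems of Nakao \cite{Na} and
Le Gall \cite{LG}. In any dimension, Zhang \cite{Zh} obtains strong well-posedness and stability
for nondegenerate coefficients with $\nabla\sigma\in L^p$. We ask whether the same is true for
\eqref{SHE}: \emph{does nondegeneracy give pathwise uniqueness for Sobolev coefficients that are not
$3/4$-H\"older?} As far as we know this has been open, even for $\sigma(u)=1+\min\{|u|^{1/2},1\}$.
We show that the answer is yes.

We allow $u$ to take values in $\R^d$. Then $W$ has $d$ independent components and $\sigma$ is a
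$d\times d$ matrix. The coefficients are bounded Borel functions, and $\phi$ is bounded and
continuous. Let $G_t$ and $P_t$ be the heat kernel and the semigroup of $\frac12\Delta$ on $D$. We
write $\sigma(u)$ for the field $\sigma(s,y,u(s,y))$, and similarly $b(u)$. Suppose that $W$ is a white
noise for a filtration $(\F_t)$ satisfying the usual conditions. A \emph{solution} is a continuous
adapted field such that, for each $(t,x)$, almost surely
\begin{equation}\label{mild}
u(t,x)=P_t\phi(x)+\int_0^t\!\!\int_DG_{t-s}(x-y)\big[b(u)\,\dif y\dif s+\sigma(u)\,W(\dif s,\dif y)\big].
\end{equation}
It is \emph{strong} if it is adapted to the augmented filtration of $W$. \emph{Pathwise uniqueness}
means that any two solutions with the same filtration, noise and initial value coincide. We use two
assumptions on $\sigma$.
\begin{itemize}
\item[\HK] There are $K\geq1$ and $\alpha\in(0,1)$ such that, for all $t,x$ and $a,a',\xi\in\R^d$,
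\[
K^{-1}|\xi|\leq|\sigma^{\mathrm t}(t,x,a)\xi|\leq K|\xi|,\qquad
|\sigma(t,x,a)-\sigma(t,x,a')|\leq K|a-a'|^\alpha .
\]
\item[\SG] There is a Borel function $g:\R^d\to[0,\infty]$ with $\|g\|_{L^p}\leq K$ such that,
for all $t,x$ and $a\neq a'$,
\[
|\sigma(t,x,a)-\sigma(t,x,a')|\leq|a-a'|^\gamma\big(K+g(a)+g(a')\big).
\]
\end{itemize}
To describe the drifts, fix a bounded Borel function $b^0$ that is Lipschitz in $a$ with constant
$L$, and a nonnegative $k\in L^2(D)\cap L^\infty(D)$. Let $\sB$ be the set of Borel functions $b$ with
$|b(t,x,a)-b^0(t,x,a)|\leq k(x)$. On the circle, every bounded Borel drift belongs to such a set.

\begin{theorem}\label{Main}
Let $d=1$, and let $\sigma$ satisfy \HK{} and \SG{} with
\begin{equation}\label{range}
2\leq p\leq4,\qquad \tfrac23+\tfrac1{3p}<\gamma<1 .
\end{equation}
Then the following statements hold.
\begin{enumerate}[\bf(A)]
\item For every $b\in\sB$ and $\phi\in C_b(D)$, equation \eqref{SHE} has a strong solution
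$u^{b,\sigma,\phi}$, and pathwise uniqueness holds.
\item If $b,b'\in\sB$, $b\leq b'$ and $\phi\leq\phi'$, then
$u^{b,\sigma,\phi}\leq u^{b',\sigma,\phi'}$ almost surely.
\item For all $b,b'\in\sB$,
\[
\sup_{t,x}\E\big|u^{b,\sigma,\phi}-u^{b',\sigma,\phi}\big|(t,x)\leq
C\Big(\int_0^Ts^{-1/4}\|b(s)-b'(s)\|^2_{L^2(D\times\R)}\dif s\Big)^{1/2}.
\]
\item There is $\theta=\theta(\gamma,p)>0$ such that, if $\sigma'$ satisfies the same assumptions
as $\sigma$, then
\[
\E\big|u^{b^0,\sigma,\phi}-u^{b^0,\sigma',\phi'}\big|(t,x)\leq
e^{Lt}P_t|\phi-\phi'|(x)+C\|\sigma-\sigma'\|_\infty^\theta .
\]
\end{enumerate}
The constants depend only on $T,K,\alpha,\gamma,p,L,k$ and the sup norms of $b^0,\phi,\phi'$.
\end{theorem}

\begin{corollary}\label{Cor}
Let $\sigma:\R\to\R$ be bounded, continuous and bounded away from zero. Theorem \ref{Main} applies
in each of the following cases.
\begin{enumerate}[(i)]
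\item $\sigma$ is locally absolutely continuous, and its derivative is in $L^r+L^\infty$ for some $r>3/2$.
\item $\iint|\sigma(a)-\sigma(a')|^p|a-a'|^{-1-\gamma p}\dif a\dif a'<\infty$ for some
$2\leq p<\infty$ and $\max\{\frac34,\frac23+\frac1{3p}\}<\gamma<1$.
\end{enumerate}
\end{corollary}

For example, let $\beta\in(1/3,1)$ and let $(a_j)$ be dense in $\R$. Both
\[
1+\min\{|a|^\beta,1\}\qquad\text{and}\qquad 1+\sum_{j\geq1}2^{-j}\min\{((a-a_j)^+)^\beta,1\}
\]
satisfy (i). The second function is not H\"older of any order greater than $\beta$ on any interval.

The results of \cite{MP,LXY} concern scalar equations. For systems we prove the following.

\begin{theorem}\label{Sys}
Let $D=\T$ and $d\geq1$, and let $b$ be bounded and Lipschitz in $a$. Suppose that $\sigma$ satisfies
\HK{} and {\bf (S$^1_p$)} with $p>d$ and $p\geq2$. Then \eqref{SHE} has a strong solution for every
continuous $\phi$, and pathwise uniqueness holds. In particular, this is so if $\sigma=\sigma(a)$ is
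bounded, continuous and uniformly nondegenerate, with $\nabla\sigma\in L^p(\R^d)$ for such a $p$.
\end{theorem}

When $d\geq2$, this covers $\sigma(a)=(1+\min\{|a|^\beta,1\})\mathbb I$ for every $\beta>0$.

\begin{remark}
For $g=0$ and $p=4$, condition \eqref{range} is the Mytnik--Perkins condition $\gamma>3/4$, and we
claim no novelty in that case. Unlike \cite{MP,LXY}, we do not allow $\sigma$ to vanish or to be
unbounded. We make no assertion about arbitrary nondegenerate H\"older coefficients of order below
$3/4$, and we do not prove that the exponents $3/2$ and $1/3$ are optimal.
\end{remark}

\begin{remark}
The main idea is taken from \cite{Zh}. The increments of $\sigma$ are bounded by a maximal function
evaluated along the two solutions. This random weight is controlled by a Krylov estimate and
Khasminskii's lemma, and strong solutions are obtained from a stability estimate. Once a Krylov
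estimate for \eqref{SHE} is available, this scheme gives Theorem \ref{Sys}, but it needs a
square-integrable derivative. To go further when $d=1$, we work in $L^1$ with time steps of length $h$.
By convexity, the noise can increase $\E|u-v|$ in one step only to the extent that it exceeds
$P_h|u-v|$. We show that the expected excess is $o(h)$.

Several other tools are borrowed. Freezing the coefficient over a last short time interval is due to
Fournier and Printems \cite{FP}. The bridge identity in Lemma \ref{bridge} is used for rough initial
data in \cite{CD}. The finite bootstrap in Section 4 follows a pattern familiar from local laws for
random matrices \cite{EKYY}. The treatment of measurable drifts by comparison and Girsanov's theorem
follows \cite{GP,BGP,Gy}.
\end{remark}

Section 2 collects elementary bounds and proves Corollary \ref{Cor}. Section 3 contains the Krylov
and Khasminskii estimates, and Section 4 the one-step estimate. Lipschitz drifts are treated in
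Section 5. Theorems \ref{Main} and \ref{Sys} are proved in Sections 6 and 7.

Enlarging $K$, we assume that all drifts and initial values are bounded by $K$. The letter $C$ denotes a
constant that depends only on $T,K,\alpha,\gamma,p,d$, and in Sections 6 and 7 also on $L$ and $k$.
Further dependence is shown by subscripts. We write $\|\cdot\|_m$ for the norm of $L^m(\Omega)$.

\section{Preliminaries}

On the circle, $|x-y|$ denotes the geodesic distance. For $0<t\leq T$ and $R>0$ we have
\begin{equation}\label{heat}
G_t\leq Ct^{-1/2},\qquad C^{-1}t^{-1/2}\leq\|G_t\|_{L^2}^2\leq Ct^{-1/2},\qquad
\int_{|y|>R}G_t(y)\dif y\leq2e^{-R^2/(2t)}.
\end{equation}
Let $\sS(\sigma)$ be the class of continuous adapted fields that satisfy \eqref{mild} with $b(u)$ replaced by
some predictable field $f$, $|f|\leq K$. We call $f$ the \emph{forcing}. Writing $u_t=u(t,\cdot)$,
every $u\in\sS(\sigma)$ satisfies
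\begin{equation}\label{restart}
u(t+r,x)=P_ru_t(x)+\int_t^{t+r}\!\!\int_DG_{t+r-s}(x-y)\big[f\,\dif y\dif s+\sigma(u)\,W(\dif s,\dif y)\big].
\end{equation}
Since the integrands are bounded, Burkholder's inequality and the usual heat kernel bounds
(see \cite[Chapter 3]{Wa}) give, for every $m\geq2$,
\begin{equation}\label{mom}
\|u(t+r,x)-P_ru_t(x)\|_m\leq C_mr^{1/4},\qquad
\|u(t,x)-u(t',x')\|_m\leq C_m\big(\rho^{1/2}+(t\wedge t')^{-1/2}\rho\big),
\end{equation}
where $\rho=|t-t'|^{1/2}+|x-x'|$. The last term comes from $P_t\phi$.

\begin{lemma}\label{bridge}
For Borel $\psi\geq0$, $x\in D$ and $0<s<r\leq T$,
\[
\int_DG^2_{r-s}(x-y)\,(P_s\psi(y))^2\dif y\leq C\big(s^{-1/2}+(r-s)^{-1/2}\big)(P_r\psi(x))^2 .
\]
\end{lemma}
\begin{proof}
Put $\ell=s(r-s)/r$. On the line, $y\mapsto G_{r-s}(x-y)G_s(y-y')$ is $G_r(x-y')$ times a translate of
$G_\ell$. On the circle, periodization shows that it is a mixture of translates of $G_\ell$ with the same
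total mass. Hence $y\mapsto G_{r-s}(x-y)P_s\psi(y)$ is a mixture of translates of $G_\ell$ with total mass
$P_r\psi(x)$. Apply Minkowski's inequality, \eqref{heat} and $\ell^{-1}=s^{-1}+(r-s)^{-1}$.
\end{proof}

\begin{lemma}\label{gauss}
Let $\zeta$ be a Gaussian vector in $\R^d$ with covariance $\Sigma\geq S^2\mathbb I$, $S>0$. For $a\in\R^d$
and $0<r_1\leq r_2$,
\[
\P(|\zeta-a|\leq r_1)\leq(r_1/r_2)^d\,e^{r_2^2/(2S^2)}\,\P(|\zeta-a|\leq r_2).
\]
\end{lemma}
\begin{proof}
Let $\varphi$ be the density of $\zeta$ and let $c=\Sigma^{-1}(a-\E\zeta)$. By the symmetry of the ball,
\[
r^{-d}\,\P(|\zeta-a|\leq r)=\varphi(a)\int_{|y|\leq1}e^{-r^2\langle\Sigma^{-1}y,y\rangle/2}
\cosh(r\langle c,y\rangle)\dif y .
\]
The hyperbolic cosine increases with $r$, and the exponential lies in $[e^{-r^2/(2S^2)},1]$.
\end{proof}

Let $\cM$ be the Hardy--Littlewood maximal operator, which is bounded on $L^r(\R^d)$ for $r>1$.
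A continuous $\sigma\in W^{1,1}_{\rm loc}(\R^d)$ satisfies
\[
|\sigma(a)-\sigma(a')|\leq C|a-a'|\big(\cM|\nabla\sigma|(a)+\cM|\nabla\sigma|(a')\big)
\]
for all $a\neq a'$; see \cite{Haj} and \cite[Lemma 2.1]{Zh}. Together with Morrey's inequality, this shows that the
last sentence of Theorem \ref{Sys} follows from the rest of that theorem. The scalar examples are checked
in a similar way.

\begin{proof}[Proof of Corollary \ref{Cor}]
In both cases $\sigma$ is H\"older continuous by Morrey's inequality. Let $I$ be the interval with
endpoints $a$ and $a'$. As $\sigma$ is bounded, we only need \SG{} for $|I|\leq1$.

(i) Since $L^r\subset L^{r'}+L^\infty$ for $r'<r$, we may assume $3/2<r<2$. Write the derivative of $\sigma$ as
$f_1+f_2$ with $f_1\in L^r$ and $f_2\in L^\infty$. Following Hedberg \cite{He}, we take a geometric mean with
weights $r/2$ and $1-r/2$:
\[
\int_I|f_1|\leq\min\big\{2|I|\,\cM f_1(a),\ |I|^{1-1/r}\|f_1\|_{L^r}\big\}
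\leq2\|f_1\|_{L^r}^{1-r/2}\,|I|^{3/2-1/r}\,(\cM f_1(a))^{r/2}.
\]
The last factor is in $L^2$. So \SG{} holds with $p=2$ and $\gamma=3/2-1/r\in(5/6,1)$.

(ii) Define $g\in L^p$ by $g(a)^p=\int|\sigma(a)-\sigma(c)|^p|a-c|^{-1-\gamma p}\dif c$. Averaging over $c\in I$ the
inequality $|\sigma(a)-\sigma(a')|\leq|\sigma(a)-\sigma(c)|+|\sigma(a')-\sigma(c)|$ gives
$|\sigma(a)-\sigma(a')|\leq|I|^\gamma(g(a)+g(a'))$. If $p>4$, use $g\leq1+g1_{\{g>1\}}$ and
$g1_{\{g>1\}}\in L^4$.
\end{proof}

Finally, let $\varrho_n$ be a standard mollifier in the variable $a$, supported in $\{|a|\leq1/n\}$. If
$\sigma$ satisfies \HK{} and \SG, then $\sigma_n=\sigma*\varrho_n$ is Lipschitz in $a$ and
$\|\sigma_n-\sigma\|_\infty\leq Kn^{-\alpha}$. For large $n$ it satisfies both assumptions, with $2K$ and
$g*\varrho_n$ in place of $K$ and $g$.

\section{Estimates of Krylov and Khasminskii type}

\begin{theorem}\label{Krylov}
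Let $\sigma$ satisfy \HK{} and let $u\in\sS(\sigma)$. For $0\leq t<t+\tau\leq T$ and $x\in D$, the conditional
law of $u(t+\tau,x)$ given $\F_t$ almost surely has a density bounded by $C\tau^{-d/4}$.
\end{theorem}
\begin{proof}
Put $Y=u(t+\tau,x)$. Fix $A\in\F_t$ of positive probability, and work throughout under $\P(\cdot\,|A)$. The noise
after time $t$ is still white, so the first bound in \eqref{mom} remains valid from time $t$ onwards. It
suffices to show that the law of $Y$ has a density bounded by $C\tau^{-d/4}$, with $C$ independent of $A$.

{\bf (1)} For $0<\ell\leq\tau$ put $t'=t+\tau-\ell$ and
\[
Y_\ell=P_\ell u_{t'}(x)+\int_{t'}^{t+\tau}\!\!\int_DG_{t+\tau-s}(x-y)\,
\sigma\big(s,y,P_{s-t'}u_{t'}(y)\big)W(\dif s,\dif y).
\]
The integrand is $\F_{t'}$-measurable. By \eqref{heat}, $Y_\ell$ is therefore conditionally Gaussian given
$\F_{t'}$, with covariance at least $C^{-1}\ell^{1/2}\mathbb I$. By \eqref{restart}, \eqref{mom} and the inequalities of
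Burkholder and Minkowski,
\begin{equation}\label{freeze}
\|Y-Y_\ell\|_m\leq K\ell+C_m\Big(\int_0^\ell\|G_s\|_{L^2}^2\,\ell^{\alpha/2}\dif s\Big)^{1/2}
\leq C_m\ell^{(1+\alpha)/4}.
\end{equation}

{\bf (2)} Let $\kappa=\alpha/(3+\alpha)$, so that $(1-\kappa)(1+\alpha)=1+2\kappa$. For $\lambda\in(0,1]$ set
\[
r=\tau^{1/4}\lambda,\qquad \ell=\tau\lambda^{4(1-\kappa)},\qquad \eta=r\lambda^\kappa/4 .
\]
Then \eqref{freeze} gives $\|Y-Y_\ell\|_m\leq C_m\eta\lambda^\kappa$. Taking $m$ large, we get
$\P(|Y-Y_\ell|>\eta)\leq C\lambda^{d+1}$. Moreover $r/2+\eta\leq r-\eta$ and
$r^2/\ell^{1/2}=\lambda^{2\kappa}$. Applying Lemma \ref{gauss} conditionally on $\F_{t'}$, we obtain for every $a\in\R^d$
\begin{align*}
\P(|Y-a|\leq r/2)&\leq\P(|Y_\ell-a|\leq r/2+\eta)+C\lambda^{d+1}\\
&\leq2^{-d}(1+C\lambda^\kappa)\,\P(|Y_\ell-a|\leq r-\eta)+C\lambda^{d+1}\\
&\leq2^{-d}(1+C\lambda^\kappa)\,\P(|Y-a|\leq r)+C\lambda^{d+1}.
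\end{align*}
Thus $\pi(\lambda)=\lambda^{-d}\sup_a\P(|Y-a|\leq\tau^{1/4}\lambda)$ satisfies
\[
\pi(\lambda/2)\leq(1+C\lambda^\kappa)\pi(\lambda)+C\lambda,\qquad \pi(1)\leq1 .
\]
It follows that $\sup_j\pi(2^{-j})\leq C$. Covering by small cubes shows that the law of $Y$ is at most
$C\tau^{-d/4}$ times Lebesgue measure.
\end{proof}

We use Khasminskii's lemma in the following form. Let $X\geq0$ be progressively measurable on $[t,t']$, and let
$\Lambda$ be $\F_t$-measurable. If $\E(\int_s^{t'}X_r\dif r\,|\,\F_s)\leq\Lambda$ almost surely for each
$s\in[t,t']$, then
\begin{equation}\label{Kh}
\E\Big[\Big(\int_t^{t'}X_r\dif r\Big)^m\,\Big|\,\F_t\Big]\leq m!\,\Lambda^m,\qquad m\in\mathbb N .
\end{equation}
Indeed, write the power as $m!$ times an integral over ordered times and condition successively.

\begin{lemma}\label{weighted}
Let $d=1$, let $\sigma$ satisfy \HK{} and let $u\in\sS(\sigma)$. Let $\psi$ and $\chi$ be nonnegative random
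functions on $D$ and $\R$ respectively, jointly measurable with respect to $\F_t$ and the Borel sets. Then,
for $0<r\leq T-t$, $x\in D$ and $m\in\mathbb N$,
\[
\E\Big[\Big(\int_0^r\!\!\int_DG^2_{r-s}(x-y)(P_s\psi(y))^2\chi(u(t+s,y))\dif y\dif s\Big)^m\,\Big|\,\F_t\Big]
\leq m!\,\big(Cr^{1/4}\|\chi\|_{L^1}(P_r\psi(x))^2\big)^m .
\]
\end{lemma}
\begin{proof}
Let $0\leq s_0<r$. By Theorem \ref{Krylov} and Lemma \ref{bridge}, the integral over $s\in[s_0,r]$ has conditional
expectation given $\F_{t+s_0}$ at most
\[
C\|\chi\|_{L^1}(P_r\psi(x))^2\int_{s_0}^r(s-s_0)^{-1/4}\big(s^{-1/2}+(r-s)^{-1/2}\big)\dif s
\leq Cr^{1/4}\|\chi\|_{L^1}(P_r\psi(x))^2 .
\]
Now apply \eqref{Kh}.
\end{proof}

\section{A one-step estimate}

In this section and the next, $d=1$ and both $\sigma$ and $\sigma'$ satisfy \HK, \SG{} and \eqref{range}. The function $g$ is
the one attached to $\sigma$. The fields $u\in\sS(\sigma)$ and $v\in\sS(\sigma')$ are driven by the same noise. They have
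forcings $f,f'$ and initial values $\phi,\phi'$. Put $Z=u-v$ and
\[
q=\frac1{1-\gamma},\qquad \nu=\min\Big\{q,\ 1+q\Big(1-\frac1p\Big)\Big\}.
\]
Condition \eqref{range} says that $q(1-1/p)>3$. As $p\leq4$, this implies $q>4\geq p$ and $\nu>4$. We can therefore fix an
integer $n_0\geq10$ such that $\eps=1/n_0$ satisfies
\begin{equation}\label{eps}
(\tfrac14-\eps)\nu-(3q+1)\eps\geq1 .
\end{equation}
For a given time $t$, let $N$ be the continuous version of
\[
N(r,y)=\int_t^{t+r}\!\!\int_DG_{t+r-s}(y-y')\,[\sigma(u)-\sigma'(v)]\,W(\dif s,\dif y').
\]

\begin{proposition}\label{step}
Let $h\in(0,1)$ and $\|\sigma-\sigma'\|_\infty\leq h$. For $h^\eps\leq t\leq T-h$ and $x\in D$,
\[
\E\big(|N(h,x)|-P_h|Z_t|(x)\big)^+\leq Ch^{1+\eps}.
\]
\end{proposition}
\begin{proof}
We call an event \emph{negligible} if its probability is at most $C_mh^m$ for every $m$. Here $C_m$ must not depend on
$h$, on the space-time points involved, or on the particular fields and coefficients.

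{\bf (1)} \emph{A random threshold.} Put $w=h^{1/4-\eps}$ and $R=h^{1/2-\eps}$. Let $U$ and $U'$ be the closed intervals of
radius $w$ centred at $u(t,x)$ and $v(t,x)$. Define
\begin{gather*}
\chi=(K+g)^21_U,\qquad \chi'=(K+g)^21_{U'},\qquad B^2=h^{1/4}\big(\|\chi\|_{L^1}+\|\chi'\|_{L^1}\big),\\
\delta=h+(h^{-3\eps}B)^q,\qquad M(r,y)=P_r(|Z_t|+\delta)(y).
\end{gather*}
All of these are $\F_t$-measurable, and
\begin{equation}\label{delta}
M\geq\delta\geq h,\qquad \delta^{\gamma-1}B\leq h^{3\eps}.
\end{equation}
We claim that
\begin{equation}\label{Edelta}
\E\delta\leq Ch .
\end{equation}
Let $J=\int_Ug^p$ and $J'=\int_{U'}g^p$. Both are at most $K^p$. By Theorem \ref{Krylov} and $t\geq h^\eps$,
\[
\E J=\int_\R g^p(a)\,\P(|u(t,x)-a|\leq w)\dif a\leq Ch^{-\eps}w,
\]
and the same bound holds for $J'$. H\"older's inequality gives $\|\chi\|_{L^1}\leq C(w+w^{1-2/p}J^{2/p})$, and likewise for
$\chi'$. Since $h^{1/4}\leq w\leq1$ and $q\geq p$,
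\[
\E B^q\leq Cw^q+Cw^{q(1-1/p)}\,\E(J+J')\leq Ch^{-\eps}w^\nu .
\]
Now \eqref{Edelta} follows from \eqref{eps}.

{\bf (2)} \emph{A finite bootstrap.} For $0\leq j\leq2n_0+1$ put
\[
\Theta_j=h^{-2+j\eps},\qquad Q_j=\{(r,y):0<r\leq h,\ |y-x|\leq(2n_0+1-j)R\}.
\]
We prove by induction on $j$ that
\begin{equation}\label{claim}
\text{for each }(r,y)\in Q_j,\text{ the event }\{|N(r,y)|>\Theta_jM(r,y)\}\text{ is negligible.}
\end{equation}
For $j=0$ this holds because $\Theta_0M\geq h^{-1}$ and $\|N(r,y)\|_m\leq C_m$.

Assume \eqref{claim} for some $j\leq2n_0$, and note that $\Theta_j\geq1$. Call a point $(s,y')\in Q_j$ \emph{good} if
\[
|N(s,y')|\leq\Theta_jM(s,y'),\qquad u(t+s,y')\in U,\qquad v(t+s,y')\in U' .
\]
By \eqref{mom},
\[
\|u(t+s,y')-u(t,x)\|_m\leq C_m\big(R^{1/2}+h^{-\eps/2}R\big)\leq C_mh^{\eps/2}w,
\]
and the same is true of $v$. Hence, for each point of $Q_j$, the event that it is not good is negligible. At a good point,
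\eqref{restart} and \eqref{delta} give
\[
|Z(t+s,y')|\leq P_s|Z_t|(y')+2Kh+|N(s,y')|\leq C\Theta_jM(s,y').
\]
Since $\Theta_j\geq1$ and $M\geq\delta$, it follows that $|Z(t+s,y')|^\gamma\leq C\Theta_j\delta^{\gamma-1}M(s,y')$. By \SG, at a
good point we thus have
\begin{equation}\label{good}
|\sigma(u)-\sigma'(v)|^2(t+s,y')\leq C\Theta_j^2\delta^{2\gamma-2}M(s,y')^2\,\big[\chi(u)+\chi'(v)\big](t+s,y')+2h^2 .
\end{equation}

Let $(r,y)\in Q_{j+1}$. Then $N(r,y)$ is the terminal value of a continuous martingale that starts from zero at time $t$ and
has total quadratic variation
\[
A=\int_0^r\!\!\int_DG^2_{r-s}(y-y')\,|\sigma(u)-\sigma'(v)|^2(t+s,y')\dif y'\dif s .
\]
If $|y'-y|\leq R$ and $0<s\leq r$, then $(s,y')\in Q_j$. We split the integral into three parts.
\begin{itemize}
\item The points with $|y'-y|>R$ contribute at most $Ce^{-h^{-2\eps}/2}\leq Ch^3$, by \eqref{heat}.
\item On the remaining points that are not good we use $|\sigma(u)-\sigma'(v)|\leq2K$. By Fubini's theorem their contribution
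has expectation at most $C_mh^m$ for every $m$. So it is at most $h^3$ outside a negligible event.
\item On the good points we use \eqref{good}. We apply Lemma \ref{weighted} with $\psi=|Z_t|+\delta$, once to $(u,\chi)$ and once
to $(v,\chi')$, and then Markov's inequality. Outside a negligible event their contribution is at most
\[
C\Theta_j^2\delta^{2\gamma-2}\,h^{-\eps}B^2M(r,y)^2+Ch^{5/2}.
\]
\end{itemize}
We have $\Theta_jM\geq h$ and $5\eps\leq1/2$. So \eqref{delta} shows that, outside a negligible event,
\[
A\leq C_0h^{5\eps}\Theta_j^2M(r,y)^2 .
\]
Because $M(r,y)$ is $\F_t$-measurable, the exponential martingale inequality gives
\[
\P\big(|N(r,y)|>h^\eps\Theta_jM(r,y),\ A\leq C_0h^{5\eps}\Theta_j^2M(r,y)^2\big)\leq2\exp\big(-h^{-3\eps}/(2C_0)\big).
\]
This proves \eqref{claim} for $j+1$.

{\bf (3)} For $j=2n_0+1$ we have $\Theta_j=h^\eps$ and $(h,x)\in Q_j$. Outside a negligible event, therefore,
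$|N(h,x)|\leq P_h|Z_t|(x)+h^\eps\delta$. On that event we use $\|N(h,x)\|_2\leq C$ and the Cauchy--Schwarz inequality. We obtain
\[
\E\big(|N(h,x)|-P_h|Z_t|(x)\big)^+\leq h^\eps\,\E\delta+Ch^2,
\]
and \eqref{Edelta} completes the proof.
\end{proof}

\section{Equations with Lipschitz drifts}

\begin{proposition}\label{L1}
In the setting of Section 4, suppose that $f-f'\leq L|u-v|$ for some constant $L\geq0$. Then, for all $(t,x)$,
\[
\E(u-v)^+(t,x)\leq e^{Lt}P_t(\phi-\phi')^+(x)+C_L\|\sigma-\sigma'\|_\infty^{\eps/4}.
\]
\end{proposition}
\begin{proof}
Write $z_t(x)=\E Z^+(t,x)$. This function is bounded by \eqref{mom}, so we may assume
$\|\sigma-\sigma'\|_\infty<h_0:=1/(2+2L)$. Choose $h$ with $\|\sigma-\sigma'\|_\infty<h<h_0$.

{\bf (1)} Let $h^\eps\leq t\leq T-h$. Put $N=N(h,x)$, $\mu_\pm=P_hZ_t^\pm(x)$ and $\mu=\mu_++\mu_-=P_h|Z_t|(x)$. By
\eqref{restart},
\[
Z(t+h,x)=\mu_+-\mu_-+N+F,\qquad F=\int_0^h\!\!\int_DG_{h-s}(x-y)(f-f')(t+s,y)\dif y\dif s .
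\]
Let $\lambda=\mu_+/\mu$, with $\lambda=0$ if $\mu=0$. Then $\mu_+-\mu_-+N=\lambda(N+\mu)+(1-\lambda)(N-\mu)$. By convexity and the
identity $(N+\mu)^+=N+\mu+(-N-\mu)^+$,
\[
(\mu_+-\mu_-+N)^+\leq\lambda(N+\mu)^++(1-\lambda)(N-\mu)^+\leq\mu_++\lambda N+(|N|-\mu)^+ .
\]
Since $\lambda$ is bounded and $\F_t$-measurable, $\E(\lambda N)=0$. Proposition \ref{step} then gives
\begin{equation}\label{noise}
\E(\mu_+-\mu_-+N)^+\leq P_hz_t(x)+Ch^{1+\eps}.
\end{equation}
Next, $Z^+(t+h,x)\leq(\mu_+-\mu_-+N)^++1_{\{Z(t+h,x)>0\}}F$. By the assumption on $f-f'$,
\[
1_{\{Z(t+h,x)>0\}}F\leq LhZ^+(t+h,x)+L\int_0^h\!\!\int_DG_{h-s}(x-y)\,|Z(t+s,y)-Z(t+h,x)|\dif y\dif s .
\]
By \eqref{mom}, the last double integral has expectation at most $Ch^{5/4}$. Combining this with \eqref{noise}, we find
\begin{equation}\label{rec}
(1-Lh)\,z_{t+h}\leq P_hz_t+C_Lh^{1+\eps}.
\end{equation}

{\bf (2)} Now let $t\in[0,T]$. If $t\leq2h^\eps$, put $t_0=t$. Otherwise choose $t_0\in[h^\eps,2h^\eps]$ so that $(t-t_0)/h$ is an
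integer. By \eqref{mom}, $z_{t_0}\leq P_{t_0}(\phi-\phi')^++Ch^{\eps/4}$. We apply \eqref{rec} $i=(t-t_0)/h$ times. Since
$(1-Lh)^{-i}\leq e^{Lt+L^2Th}$, we get
\[
z_t\leq e^{Lt}P_t(\phi-\phi')^++C_Lh^{\eps/4}.
\]
It remains to let $h\downarrow\|\sigma-\sigma'\|_\infty$.
\end{proof}

\begin{corollary}\label{Lip}
Let $\sigma$ be as in Theorem \ref{Main}. Statements {\bf(A)} and {\bf(B)} hold for all bounded drifts that are Lipschitz in $a$,
and {\bf(D)} holds with $\theta=\eps/4$.
\end{corollary}
\begin{proof}
Let $b$ be such a drift, with Lipschitz constant $L$. Apply Proposition \ref{L1} to $(u,v)$ and to $(v,u)$, and add the two
bounds. This gives the inequality in {\bf(D)} for any two solutions with drift $b$, and in particular pathwise uniqueness. If
$b\leq b'$, then $b(u)-b'(v)\leq L|u-v|$, so the same proposition gives {\bf(B)}.

For existence, let $u_n$ be the strong solution with coefficients $b$ and $\sigma_n=\sigma*\varrho_n$, obtained by Picard iteration
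\cite{Wa}. By the inequality just proved, $u_n(t,x)$ is Cauchy in $L^1(\Omega)$, uniformly in $(t,x)$. The limit is adapted to the
noise. It has a continuous version by Kolmogorov's criterion, because the increment bounds for $u_n-P_t\phi$ are uniform in $n$. The
coefficients are bounded and continuous in $a$, so we can pass to the limit in \eqref{mild}.
\end{proof}

\section{Proof of Theorem \ref{Main}}

Statement {\bf(D)} is contained in Corollary \ref{Lip}. We fix $\sigma$ and omit it from the notation.

{\bf (1)} \emph{Uniqueness of the joint law.} Let $b,b'\in\sB$, and let $(u,W)$ be a solution with drift $b$ and initial value $\phi$.
The field $\vartheta=(b(u)-b'(u))/\sigma(u)$ satisfies $|\vartheta|\leq2Kk$. Hence $\iint\vartheta^2\leq C$, where the integral is over
$[0,T]\times D$. By Girsanov's theorem, $\widetilde W(\dif s,\dif y)=W(\dif s,\dif y)+\vartheta\,\dif y\dif s$ is a white noise under
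\[
\dif\Q=\mathcal E\,\dif\P,\qquad \mathcal E=\exp\Big(-\iint\vartheta\,\dif W-\frac12\iint\vartheta^2\Big).
\]
Under $\Q$, the pair $(u,\widetilde W)$ solves the equation with drift $b'$.

Take first $b'=b^0$. By Corollary \ref{Lip}, $u$ is then a fixed Borel function of $\widetilde W$, independent of the probability space.
The same is therefore true of $W$ and of
$\dif\P/\dif\Q=\exp(\iint\vartheta\,\dif\widetilde W-\frac12\iint\vartheta^2)$. Thus the law of $(u,W)$ under $\P$ is determined by $b$ and $\phi$.

Now let $b'\in\sB$ be arbitrary, and let $u'$ be a solution with drift $b'$ and initial value $\phi$. By the previous paragraph, $u'$ has the law of
$u$ under $\Q$. The variable $X=u(t,x)$ has second moment at most $C$ under both measures. Since
$1-\sqrt y\leq-\frac12\log y$,
\[
\E(1-\sqrt{\mathcal E})^2=2\,\E(1-\sqrt{\mathcal E})\leq-\E\log\mathcal E=\tfrac12\,\E\iint\vartheta^2 .
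\]
Also $|\E X(1-\mathcal E)|\leq\|X(1+\sqrt{\mathcal E})\|_2\,\|1-\sqrt{\mathcal E}\|_2$. Hence
\begin{equation}\label{means}
|\E u(t,x)-\E u'(t,x)|^2\leq C\,\E\iint|b(u)-b'(u)|^2 .
\end{equation}

{\bf (2)} \emph{Stability.} Let $c$ be a Borel function with $|c(s,y,a)|\leq2k(y)$, and let $u\in\sS(\sigma)$. By Theorem \ref{Krylov} and
Chebyshev's inequality, for $\rho\in(0,\infty]$,
\begin{equation}\label{occ}
\E\iint|c(u)|^2\leq C\int_0^T\!\!\int_D\int_{-\rho}^{\rho}s^{-1/4}|c(s,y,a)|^2\dif a\dif y\dif s+C\rho^{-2}.
\end{equation}
Suppose that $b,b'\in\sB$ are Lipschitz in $a$. Then so are $b\vee b'$ and $b\wedge b'$, which also belong to $\sB$. By comparison,
\begin{equation}\label{sandwich}
|u^b-u^{b'}|\leq u^{b\vee b'}-u^{b\wedge b'} .
\end{equation}
The expectation of the right side is a difference of means. So \eqref{means} and \eqref{occ} give
\begin{equation}\label{stab}
\sup_{t,x}\big(\E|u^b-u^{b'}|(t,x)\big)^2\leq C\int_0^T\!\!\int_D\int_{-\rho}^{\rho}s^{-1/4}|b-b'|^2\dif a\dif y\dif s+C\rho^{-2}.
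\end{equation}
The constant does not depend on the Lipschitz constants of $b$ and $b'$.

{\bf (3)} \emph{Strong existence.} For $b\in\sB$ put $b_n=b^0+(b-b^0)*\varrho_n$. Each $b_n$ is in $\sB$ and is Lipschitz in $a$, and
$b_n\to b$ almost everywhere. By \eqref{stab} and dominated convergence, the solutions $u_n=u^{b_n}$ are Cauchy in $L^1(\Omega)$, uniformly in
$(t,x)$. As in Corollary \ref{Lip}, the limit $u$ is adapted to the noise and has a continuous version. The bound on the density of $u_n(s,y)$
passes to the limit, so \eqref{occ} also holds for $u$.

Write $c_n=b_n-b^0$ and $c=b-b^0$, and decompose
\[
c_n(u_n)-c(u)=(c_n-c_j)(u_n)+\big(c_j(u_n)-c_j(u)\big)+(c_j-c)(u).
\]
We measure these terms in $L^2(\Omega\times[0,T]\times D)$. By \eqref{occ}, the first and third are small when $n$ and $j$ are large. For fixed $j$,
the second tends to zero as $n\to\infty$, by dominated convergence. Hence $c_n(u_n)\to c(u)$ in this space. Since $G\in L^2([0,T]\times D)$, and
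$b^0$ and $\sigma$ are bounded and continuous in $a$, we can pass to the limit in \eqref{mild}. Thus $u=\Psi(W)$ is a strong solution, for a Borel
map $\Psi$.

{\bf (4)} \emph{Conclusion.} If $(v,W)$ is any solution with the same data, then by step (1) it has the law of $(\Psi(W),W)$. Therefore
$v=\Psi(W)$ almost surely, which proves {\bf(A)}. If $b\leq b'$, then $b_n\leq b_n'$, so {\bf(B)} follows from Corollary \ref{Lip} in the limit.
With {\bf(B)} established, \eqref{sandwich} and hence \eqref{stab} hold for all $b,b'\in\sB$. Taking $\rho=\infty$ gives {\bf(C)}. \qed

\section{Proof of Theorem \ref{Sys}}

Let $\sigma$ and $\sigma'$ both satisfy the assumptions of the theorem, and put $\eta=\|\sigma-\sigma'\|_\infty$. Let $u$ and $v$ be corresponding
solutions with the same drift, noise and initial value. With $Z=u-v$ and $H=K+g(u)+g(v)$, we have almost everywhere
\begin{equation}\label{lin}
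|\sigma(u)-\sigma'(v)|\leq H|Z|+\eta .
\end{equation}
We set $H=0$ after time $T$.

{\bf (1)} \emph{The weight on small boxes.} Since $p\geq2$, Jensen's inequality and Theorem \ref{Krylov} give
\[
\E\big(H^2(s+\tau,y)\,|\,\F_s\big)\leq C\tau^{-d/(2p)} .
\]
Consider the dyadic boxes $Q=[i4^{-j},(i+1)4^{-j}]\times[l2^{-j},(l+1)2^{-j}]$ with $j\geq0$, and write $r_Q=2^{-j}$. By \eqref{Kh},
$\|\int_QH^2\|_m\leq C_mr_Q^{3-d/p}$. Put $\lambda=\frac12(1-d/p)>0$ and
\[
\Gamma_t=\sup_Q\ r_Q^{-2-\lambda}\int_{Q\cap\{s\leq t\}}H^2(s,y)\dif y\dif s .
\]
At most $C2^{3j}$ boxes of generation $j$ meet $[0,T]\times\T$. For $m>3/\lambda$ it follows that
$\E\Gamma_T^m\leq C_m\sum_j2^{3j-jm\lambda}<\infty$. In particular $\E\Gamma_T\leq C$.

The process $\Gamma$ is adapted, nondecreasing and left continuous. For $n\geq1$, the indicator $I_s=1_{\{\Gamma_s\leq n\}}$ is therefore
predictable and nonincreasing, and $\int_QI_sH^2\leq nr_Q^{2+\lambda}$ for every $Q$. When $4^{-j-1}<t-s\leq4^{-j}$ we have
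$G^2_{t-s}(x-y)\leq C4^je^{-2^j|x-y|}$, and when $t-s>1$ the kernel is bounded. Put $\beta=\lambda/8$. Summing over boxes, we obtain for all $(t,x)$
\begin{equation}\label{morrey}
\int_0^t\!\!\int_\T(t-s)^{-2\beta}G^2_{t-s}(x-y)I_sH^2(s,y)\dif y\dif s\leq Cn\sum_{j\geq0}2^{j(4\beta-\lambda)}\leq Cn .
\end{equation}

{\bf (2)} \emph{Stability.} Let $\widetilde Z$ be the continuous version of
\[
\widetilde Z(t,x)=\int_0^t\!\!\int_\T G_{t-s}(x-y)I_s\big[(b(u)-b(v))\dif y\dif s+(\sigma(u)-\sigma'(v))W(\dif s,\dif y)\big],
\]
and let $Z^*_t=\sup_{s\leq t,\,y\in\T}|\widetilde Z(s,y)|$. By the local property of stochastic integrals, $\widetilde Z(t,\cdot)=Z(t,\cdot)$
whenever $I_t=1$. By the factorization formula \cite{DKZ}, the stochastic part of $\widetilde Z(t,x)$ equals
\[
\frac{\sin\pi\beta}{\pi}\int_0^t(t-s)^{\beta-1}P_{t-s}Y_s(x)\dif s,
\]
where
\[
Y_s(y)=\int_0^s\!\!\int_\T(s-r)^{-\beta}G_{s-r}(y-y')I_r\,(\sigma(u)-\sigma'(v))\,W(\dif r,\dif y').
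\]
Fix $m>3/(2\beta)$. The bound $\|P_\tau\psi\|_\infty\leq C\tau^{-1/(2m)}\|\psi\|_{L^m}$ and H\"older's inequality give
\[
\E(Z^*_t)^m\leq C_m\int_0^t\Big(\E(Z_s^*)^m+\sup_y\E|Y_s(y)|^m\Big)\dif s .
\]
All these quantities are bounded, because the coefficients are bounded and $\beta<1/4$. By Burkholder's inequality, \eqref{lin} and \eqref{morrey},
\[
\E|Y_s(y)|^m\leq C_m\big(n^{m/2}\,\E(Z_s^*)^m+\eta^m\big).
\]
Gronwall's lemma now yields $\E(Z_T^*)^m\leq C_{m,n}\eta^m$. Since $Z=\widetilde Z$ on the event $\{\Gamma_T\leq n\}$, for every $\rho>0$ we have
\begin{equation}\label{sysstab}
\P\Big(\sup_{[0,T]\times\T}|u-v|>\rho\Big)\leq Cn^{-1}+C_{m,n}\,\rho^{-m}\|\sigma-\sigma'\|_\infty^m .
\end{equation}

{\bf (3)} Taking $\sigma=\sigma'$ and letting $n\to\infty$ proves pathwise uniqueness. For existence, apply \eqref{sysstab} to the strong solutions
with the Lipschitz coefficients $\sigma*\varrho_j$. They form a Cauchy sequence in probability in $C([0,T]\times\T;\R^d)$. The coefficients are
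bounded and continuous in $a$, so the limit satisfies \eqref{mild}. It is adapted to the noise, and is therefore a strong solution. \qed

\end{document}
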